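\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cond}[1]{\textup{(S$_{#1}$)}}

\title{\textsc{Quasiperiodic forcing always truncates\\ the period-doubling cascade}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simulations going back to 1983 indicate that the quasiperiodically forced
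logistic map doubles only finitely many times. Strange non-chaotic attractors
and chaos then appear in place of Feigenbaum's accumulation point. We prove
that the cascade is truncated, for every frequency and every non-zero
amplitude. If the attracting region around the critical curve splits $n$ times
at forcing amplitude $\epsilon$, then $n\leq C(1+\log^+(1/|\epsilon|))$, and
this logarithmic order is attained.

The reason is a global rigidity theorem. If a skew product with fibre maps
$x\mapsto x^2+c(\theta)$ over an arbitrary compact base admits $n$ doublings,
then $c$ is uniformly within $C\lambda^n$ of the Feigenbaum parameter, where
$C$ and $\lambda<1$ are absolute constants. The proof combines new real bounds
for forced maps with a quasiconformal pull-back and the theorem of Dudko and
Sutherland on the Feigenbaum Julia set.
\end{abstract}

\section{Introduction}

Strange non-chaotic attractors (SNA) were found by Herman \cite{H} and by
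Grebogi, Ott, Pelikan and Yorke \cite{GOPY}. J\"ager \cite{J} showed how they
are created in quasiperiodically forced (qpf) interval maps when a stable and
an unstable curve collide. Related results were obtained by Bjerkl\"ov
\cite{B} for a forced quadratic family and by Fuhrmann \cite{F} for smooth
forcing. These works describe one bifurcation at a time, in a regime of strong
expansion and contraction. They leave aside a global question: why should
forced systems take such routes at all, rather than the period-doubling route
of their unforced counterparts?

The experimental answer is that forcing blocks the classical route. In 1983,
Kaneko \cite{K1,K2}, Arn\'eodo, Coullet and Spiegel \cite{ACS} and Franceschini
\cite{Fr} observed that invariant tori double only a finite number of times.
This number grows as the forcing is switched off. The usual test cases are
\begin{align}
(\theta,x)&\ \mapsto\ \bigl(\theta+\omega,\ 1-ax^2+\epsilon\sin(2\pi\theta)\bigr),
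 \label{eq:add}\\
(\theta,x)&\ \mapsto\ \bigl(\theta+\omega,\ a(1+\epsilon\cos(2\pi\theta))\,x(1-x)\bigr),
 \qquad |\epsilon|<1, \label{eq:mult}
\end{align}
with $\theta\in\T^1=\R/\Z$ and $a>0$. The truncation is the starting point for
the accepted picture of how SNA arise in these families; see Heagy and Hammel
\cite{HH} and the book \cite{FKP}.

The existing explanations are local. Kuznetsov and Pikovsky \cite{KP} studied
the linear response of the Feigenbaum fixed point to periodic forcing. Jorba,
Rabassa and Tatjer examined the truncation numerically \cite{JRT1} and
introduced a renormalisation operator for forced maps \cite{JRT2}; part of
their analysis rests on conjectures about its derivative. For small noise there
is a parallel theory \cite{CNR,VSK}. Such arguments suggest that
renormalisation drives a forced map away from the Feigenbaum fixed point. They
do not rule out that the doublings go on once it has left a neighbourhood of
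that point. As far as we know, the truncation has not been proved before, even
for small $\epsilon$.

Our aim is to prove it with no smallness assumption and no arithmetic
condition. We show that the unforced Feigenbaum map is the only forced
quadratic map with an infinite cascade, and we give an exponential estimate for
finite cascades.

\subsection{Overview}

The rest of this section contains the definitions and an informal account of
the mechanism. The results and their application to (\ref{eq:add}) and
(\ref{eq:mult}) are stated in Section~\ref{sec:results}.
Section~\ref{sec:comb} reduces them to a statement on the signs of the critical
orbits. The two tools are real bounds for forced maps
(Section~\ref{sec:real}) and an area estimate for the unforced map
(Section~\ref{sec:area}). They are combined in Section~\ref{sec:proof}.

\subsection{Basic definitions and notations}

Let $\Theta$ be a compact metric space, $\sigma:\Theta\to\Theta$ a
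homeomorphism and $c:\Theta\to\R$ a continuous function. A \emph{forced
quadratic map} is a skew product
\begin{equation}\label{eq:T}
T(\theta,x)=(\sigma\theta,f_\theta(x)),\qquad f_\theta(x)=x^2+c(\theta).
\end{equation}
The qpf case is $\Theta=\T^d$, $\sigma\theta=\theta+\omega$. We write
$f^k_\theta=f_{\sigma^{k-1}\theta}\circ\dots\circ f_\theta$ and call
$\Theta\times\{0\}$ the \emph{critical curve}.

\begin{definition}\label{def:cascade}
$T$ has a \emph{cascade of length $n$} if there are compact intervals
$B^m_k(\theta)$, for $0\leq m\leq n$, $k\in\Z/2^m\Z$ and $\theta\in\Theta$,
such that
\begin{itemize}
\item[(i)] for fixed $m$ and $\theta$ they are pairwise disjoint, and
$0\in B^m_0(\theta)$;
\item[(ii)] $f_\theta(B^m_k(\theta))\subseteq B^m_{k+1}(\sigma\theta)$;
\item[(iii)] $B^{m+1}_k(\theta)\subseteq B^m_k(\theta)$, with $k$ reduced
modulo $2^m$ on the right.
\end{itemize}
\end{definition}

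In other words, $T$ is $n$ times renormalisable with period two. Nothing is
assumed about the dynamics inside the $2^n$ bands, which may contain smooth
curves, SNA or chaotic attractors.

Let $c_\infty=-1.40115\ldots$ be the Feigenbaum parameter, and put
$F(z)=z^2+c_\infty$ and $\xi_k=F^k(0)$.

\begin{definition}\label{def:cycle}
A \emph{stable $2^n$-cycle of doubling type} is a family of continuous
functions $\varphi_k:\Theta\to\R$, $k\in\Z/2^n\Z$, with
$f_\theta(\varphi_k(\theta))=\varphi_{k+1}(\sigma\theta)$, such that
$\varphi_1(\theta),\dots,\varphi_{2^n}(\theta)$ are ordered like
$\xi_1,\dots,\xi_{2^n}$ on every fibre, and $Df^j_\theta(\varphi_k(\theta))\to0$
uniformly as $j\to\infty$.
\end{definition}

This is the order of the $2^n$-cycle in the unforced cascade. In the qpf case,
the last condition means that the Lyapunov exponent is negative.

The point on the fibre over $\theta$ which was critical $k$ steps earlier is
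\[
x_k(\theta)=f^k_{\sigma^{-k}\theta}(0).
\]
Thus $f_\theta(x_k(\theta))=x_{k+1}(\sigma\theta)$ and
$x_1(\sigma\theta)=c(\theta)$. Let $\nu(k)$ be the exponent of $2$ in $k$, and
let $e_m=(-1)^{m+1}$. The sign of $\xi_k$ is $e_{\nu(k)}$. We say that $T$
satisfies \cond{N} if its critical orbits have the same signs:
\begin{equation}\tag{S$_N$}
e_{\nu(k)}\,x_k(\theta)>0\qquad\text{for all }\theta\in\Theta
\text{ and }1\leq k<2^N .
\end{equation}

We write $[u,v]$ for the interval with endpoints $u,v$ in either order, $\D_r$
for the disc $\{|z|<r\}$ and $\osc g=\max g-\min g$. The letters $C$ and
$\gamma$ denote positive absolute constants, whose values may change from line
to line. They never depend on $\Theta$, $\sigma$, $c$ or $N$.

\subsection{The mechanism}

For an unforced map, an infinite cascade is one condition on one parameter. In
a forced map every fibre carries its own critical point, so there is one
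condition for each fibre. There is also one unknown $c(\theta)$ for each fibre.
The constant function $c_\infty$ solves this system, and one may hope that no
other function does.

To prove uniqueness, we use the pull-back argument of Thurston and Sullivan
\cite{S,MS} along the orbits of the base. (For fibred polynomials in general,
see \cite{Se}.) We start with a quasiconformal map which sends the points
$\xi_k$ to the points $x_k(\theta)$, and lift it about $2^N$ times. The
dilatation does not change, but it is pushed onto the set of points that have
not yet escaped under $F$. This set has exponentially small area in $N$.

The difficulty lies in the initial map. Sullivan's real bounds are obtained by
selecting the shortest interval of a cycle of disjoint intervals. In a forced
system, the iterates of an interval lie on different fibres and need not be
disjoint, so this argument is lost. Instead, we measure how much Poincar\'e
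length is dissipated when an interval is pulled back past the critical point.
The losses form a telescoping sum. They show that the geometry at level $N$
degenerates at most like $e^{C\sqrt N}$, and the decay of the area outweighs
this.

\section{Statement of the main results and applications}\label{sec:results}

\subsection{Rigidity of the cascade}

\begin{thm}\label{thm:main}
There are absolute constants $C>0$ and $0<\lambda_1<\lambda_2<1$ such that the
following holds for every forced quadratic map $T$ and every $n\geq8$.
\begin{itemize}
\item[(a)] Suppose that $T$ has a cascade of length $n$, or that $\Theta$ is
connected and $T$ has a stable $2^n$-cycle of doubling type which attracts the
critical curve. Then
\[
\sup_{\theta\in\Theta}|c(\theta)-c_\infty|\ \leq\ C\lambda_2^n .
\]
\item[(b)] If $\sup_\theta|c(\theta)-c_\infty|\leq\lambda_1^n$, then $T$ has a
cascade of length $n$.
\end{itemize}
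\end{thm}

\begin{cor}\label{cor:rigid}
A forced quadratic map has cascades of every length if and only if
$c\equiv c_\infty$.
\end{cor}

\subsection{Application to the parameter families}

A fibrewise affine change of coordinates brings (\ref{eq:add}) and
(\ref{eq:mult}) into the form (\ref{eq:T}), so the above definitions apply to
them. For either family, let $N(\omega,\epsilon)$ be the supremum of all $n$
for which some $a$ gives a cascade of length $n$, or a stable $2^n$-cycle of
doubling type attracting the critical curve.

\begin{cor}\label{cor:families}
For both families, every $\omega$ and every $\epsilon\neq0$,
\[
N(\omega,\epsilon)\ \leq\ C\bigl(1+\log^+(1/|\epsilon|)\bigr).
\]
If $|\epsilon|\leq C^{-1}$, then also
$N(\omega,\epsilon)\geq C^{-1}\log(1/|\epsilon|)$.
\end{cor}

\begin{proof}
Suppose $n\geq8$ is as in the definition of $N(\omega,\epsilon)$. Then
$\osc c\leq C\lambda_2^n$ by Theorem~\ref{thm:main}, and $-2<c<-1$ by
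Lemmas~\ref{lem:order}--\ref{lem:cycle} below. For the upper bound it therefore
suffices to show that $|\epsilon|\leq C\osc c$.

In (\ref{eq:add}), the coordinate $-ax$ gives
$c(\theta)=-a(1+\epsilon\sin(2\pi\theta))$. Hence $a>1$ and
$\osc c\geq2|\epsilon|$.

In (\ref{eq:mult}), put $\alpha(\theta)=a(1+\epsilon\cos(2\pi\theta))$ and
$A(\theta)=\prod_{k\geq0}\alpha(\theta+k\omega)^{2^{-k-1}}$. Then
$A(\theta)^2=\alpha(\theta)A(\theta+\omega)$, and the coordinate
$A(\theta)(\frac12-x)$ gives
\[
c(\theta)=-\tfrac14A(\theta+\omega)(\alpha(\theta)-2).
\]
The values of $A$ lie between the extreme values $\alpha_-\leq\alpha_+$ of
$\alpha$. From $-2<c<-1$ we get $2<\alpha_-\leq\alpha_+<6$. Comparing $c$ at
the points where $\alpha$ is extremal yields
\[
\osc c\ \geq\ \osc\log|c|\ \geq\ \log\frac{1-2/\alpha_+}{1-2/\alpha_-}
\ \geq\ \frac{2}{\alpha_-}-\frac{2}{\alpha_+}\ \geq\ \frac{2|\epsilon|}{9}.
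\]

For the lower bound, let $a$ be the Feigenbaum parameter of the unforced
family. Then $\sup|c-c_\infty|\leq C|\epsilon|$ for small $\epsilon$, and
Theorem~\ref{thm:main}(b) applies.
\end{proof}

\begin{rem}
\begin{itemize}
\item[(a)] The theorem covers any number of frequencies, periodic forcing and
bounded noise, with the same constants. Compactness of the base cannot be
dropped. For $0<q<1$, the bounded sequence $c_t=c_\infty q^{2^{t+1}}$,
$t\in\Z$, is conjugate to $F$ by the scalings $x=q^{2^t}y$.
\item[(b)] We do not determine the optimal rates $\lambda_1,\lambda_2$, and we
do not show that an SNA appears where the cascade ends. Stable cycles which
attract only a part of the critical curve are covered only if $T$ also has a
cascade.
\item[(c)] The proof uses the published theorem of Dudko and Sutherland
\cite{DS}, which is computer-assisted. It enters only through (F3) below.
\end{itemize}
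\end{rem}

Part (a) of Theorem~\ref{thm:main} will be deduced from the following
statement.

\begin{thm}\label{thm:signs}
If $T$ satisfies \cond{N} with $N\geq8$, then
$\sup_\theta|c(\theta)-c_\infty|\leq C\lambda_2^N$.
\end{thm}

\section{Cascades and critical orbits}\label{sec:comb}

\subsection{Facts about the unforced map}

For $p=2^m$ and $1\leq k\leq p$, let $I^m_k=[\xi_k,\xi_{k+p}]$. We use three
known results. The first two are classical \cite[Chapter VI]{MS}.

\begin{itemize}
\item[(F1)] \emph{Combinatorics.} The sign of $\xi_k$ is $e_{\nu(k)}$, and
$|\xi_k|>|\xi_l|$ whenever $\nu(k)<\nu(l)$. The intervals $I^m_k$ of level $m$
are pairwise disjoint and cover the critical orbit $\{\xi_l\}_{l\geq1}$. The
points $\xi_k,\xi_{k+2p},\xi_{k+3p},\xi_{k+p}$ occur in this order or its
reverse. They cut $I^m_k$ into three \emph{pieces}: two intervals of level
$m+1$ and a gap between them.

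\item[(F2)] \emph{Real bounds.} There is $\kappa>0$ such that each piece of
$I^m_k$ has length at least $\kappa|I^m_k|$, and
$|\xi_{2^{m+1}}|\leq(1-\kappa)|\xi_{2^m}|$ for all $m$.

\item[(F3)] \emph{Small area.} For $0<r<1$,
\[
\area\{z\in\C\mid F^k(z)\in\D_r\text{ for some }k\geq0\}\ \leq\ Cr^\gamma .
\]
\end{itemize}

We explain how (F3) is read off from the literature. Let $G$ be the
quadratic-like fixed point of the doubling renormalisation. Dudko and
Sutherland \cite{DS} prove that its Julia set has Hausdorff dimension less than
two, by showing that $G$ is in the \emph{lean case} of the trichotomy of Avila
and Lyubich \cite{AL}. In the lean case, the area of the set of points whose
orbit enters the domain of the $n$-th renormalisation decays exponentially in
$n$. These domains contain discs around $0$ whose radii decay geometrically.
This is (F3) for $G$. The maps $G$ and $F$ are quasiconformally conjugate near
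their Julia sets \cite{DH}, and a quasiconformal map distorts small distances
and areas by at most a power \cite{AIM}. Hence (F3) holds for $F$.

\subsection{Reduction to signs}

\begin{lem}\label{lem:order}
Suppose \cond{N} holds with $N\geq3$. On every fibre, the numbers
$x_k(\theta)$, $1\leq k\leq2^{N-2}$, are ordered like the $\xi_k$, and their
absolute values are ordered like the $|\xi_k|$. Moreover, $-2<c<-1$.
\end{lem}

\begin{proof}
Let $1\leq k<l\leq2^{N-2}+1$ with $l-k<2^{N-2}$, and put $\mu=\nu(l-k)$. There
is $0\leq j<2^{\mu+2}$ with $\nu(k+j)=\mu+1$. Then $\nu(l+j)=\mu$ and
$l+j<2^N$. So the orbits of $x_k(\theta)$ and $x_l(\theta)$ lie on opposite
sides of $0$ at some time covered by \cond{N}. Before the first such time, each
fibre map preserves or reverses their order according to their common sign.
The order is thus determined by the signs, which are the same as for $F$. For
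the absolute values, note that $|x_k(\theta)|<|x_l(\theta)|$ is equivalent to
$x_{k+1}(\sigma\theta)<x_{l+1}(\sigma\theta)$.

Finally, $x_1<0<x_2<|x_1|$ means that $c<0$ and
$|c(\sigma\theta)|<c(\theta)^2<2|c(\sigma\theta)|$. Evaluating this where $|c|$
is minimal and where it is maximal gives $1<|c|<2$.
\end{proof}

Under \cond{N}, the intervals $I^m_k(\theta)=[x_k(\theta),x_{k+2^m}(\theta)]$
with $m\leq N-3$ are therefore arranged exactly as in (F1).

\begin{lem}\label{lem:bands}
A cascade of length $n$ implies \cond{n}. Conversely, \cond{n+3} implies the
existence of a cascade of length $n$.
\end{lem}

\begin{proof}
Suppose there is a cascade, so that $x_k(\theta)\in B^m_k(\theta)$. Let $m<n$
and $p=2^m$. Assume inductively that $e_mf^p_\theta(x)$ is a decreasing function
of $|x|$ on $B^m_0(\theta)$, for every $\theta$. This is true for $m=0$. It
gives $e_mx_{2p}\leq e_mx_p$. The interval $B_0^{m+1}$ contains $0$ and
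$x_{2p}$, but not $x_p$, so $e_mx_p>0$. Hence $e_mB^{m+1}_p\subseteq(0,\infty)$,
which gives the required sign for all $x_k$ with $\nu(k)=m$. It also shows that
$|f^p_\theta(x)|$ decreases with $|x|$ on $B^{m+1}_0(\theta)$. So
$e_{m+1}f^{2p}_\theta(x)$ decreases with $|x|$ there, and the induction
continues.

For the converse, take $B^m_k(\theta)=I^m_k(\theta)$ for $1\leq k\leq 2^m$.
Properties (i) and (iii) follow from Lemma~\ref{lem:order}. For $k<p=2^m$, the
interval $I^m_k(\theta)$ misses $0$ and is mapped onto
$I^m_{k+1}(\sigma\theta)$. Since $|x_{2p}|<|x_p|$, the interval $I^m_p(\theta)$
is mapped onto $I^m_1(\sigma\theta)$.
\end{proof}

\begin{lem}\label{lem:cycle}
If $\Theta$ is connected and a stable $2^n$-cycle of doubling type attracts the
critical curve, then \cond{n} holds.
\end{lem}

\begin{proof}
Let $p=2^n$. As $\varphi_1$ is the lowest curve, $|\varphi_0|<|\varphi_k|$ for
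$0<k<p$. So $\varphi_k$ has the sign of $\varphi_k-\varphi_0$. This is the sign
of $\xi_k-\xi_p$, and hence that of $\xi_k$.

Let $\mathcal B_k$ be the set of points $(\theta,x)$ with
$f^j_\theta(x)-\varphi_{k+j}(\sigma^j\theta)\to0$. These sets are open, bounded,
pairwise disjoint and symmetric under $x\mapsto-x$. They satisfy
$T^{-1}(\mathcal B_{k+1})=\mathcal B_k$. Let $U_k(\theta)$ be the component of
the $\theta$-fibre of $\mathcal B_k$ which contains $\varphi_k(\theta)$.

We first repeat Singer's argument. If no $U_k(\theta)$ contained $0$, each
$f_\theta$ would map $U_k(\theta)$ diffeomorphically onto
$U_{k+1}(\sigma\theta)$. The inverse branches of all iterates would then be
defined on intervals of a fixed radius around the cycle, with bounded range. By
the Koebe principle ((R1) below), their derivatives on the cycle would be
bounded, which contradicts stability. So $0\in U_k(\theta_0)$ for some $k$ and
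$\theta_0$. By symmetry, $U_k(\theta_0)$ contains $\varphi_0(\theta_0)$, and
therefore $k=0$.

The critical curve is connected and covered by the sets $\mathcal B_k$, so it
lies in $\mathcal B_0$. For $0<k<p$ it is thus disjoint from $\mathcal B_k$.
Consequently $x_k$ never vanishes and has constant sign. Over $\sigma^k\theta_0$
it is joined to $\varphi_k$ by the interval $f^k_{\theta_0}(U_0(\theta_0))$,
which misses $0$. So $x_k$ has the sign of $\varphi_k$.
\end{proof}

By Lemmas~\ref{lem:bands} and \ref{lem:cycle}, Theorem~\ref{thm:signs} implies
Theorem~\ref{thm:main}(a).

\section{Real bounds for forced maps}\label{sec:real}

Throughout this section we assume \cond{N} with $N\geq8$. The goal is the
following substitute for (F2).

\begin{prop}\label{prop:real}
For $m\leq N-6$, $1\leq k\leq2^m$ and all $\theta$, each of the three pieces of
$I^m_k(\theta)$ has length at least $e^{-C\sqrt N}|I^m_k(\theta)|$.
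\end{prop}

As in the work of Epstein \cite{E} and Sullivan \cite{S}, we argue with inverse
branches.

\subsection{Poincar\'e length and square roots}

For $y_0<y_1<y_2<y_3$, the Poincar\'e length of $J=[y_1,y_2]$ in $W=(y_0,y_3)$
is
\[
\Lambda(J,W)=\log\frac{y_2-y_0}{y_1-y_0}+\log\frac{y_3-y_1}{y_3-y_2}.
\]
An infinite endpoint contributes zero. If $y_0\geq0$, and $J^2,W^2$ are the
images under squaring, then
\begin{equation}\label{eq:loss}
\Lambda(J^2,W^2)-\Lambda(J,W)
=\log\frac{(y_2+y_0)(y_3+y_1)}{(y_1+y_0)(y_3+y_2)}
\geq2\log\cosh\Bigl(\frac12\log\frac{y_2}{y_1}\Bigr).
\end{equation}
Indeed, the middle term only decreases if $y_0$ is replaced by $y_1$ and $y_3$
by $y_2$.

By a \emph{root map} on $W$ we mean a composition of non-constant affine maps
and square roots, where the latter are only applied to positive numbers. By
(\ref{eq:loss}), root maps do not increase Poincar\'e length. A root map $\psi$
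has non-negative Schwarzian derivative, so $|\psi'|^{-1/2}$ is positive and
concave on $W$. This has two consequences.

\begin{itemize}
\item[(R1)] On $J\subseteq W$, the ratio of any two values of $|\psi'|$ is at
most $e^{2\Lambda(J,W)}$.
\item[(R2)] Let $b$ be the right endpoint of $W$. If $y_1<y_2<y_3$ lie in $W$
and $\psi(y_3)=0$, then
\[
\log\frac{\psi(y_1)}{\psi(y_2)}\ \geq\
\log\frac{y_3-y_1}{y_3-y_2}-\log\frac{b-y_1}{b-y_2}.
\]
\end{itemize}

For (R2), note that $|\psi'(y)|(b-y)^2$ is non-increasing, and compare the
integrals of $|\psi'|$ and of $(b-y)^{-2}$ over $[y_1,y_3]$ and $[y_2,y_3]$. If
$b=\infty$, then $|\psi'|$ itself is non-increasing and the last term in (R2)
is zero.

\subsection{The inverse branches of the return maps}

Put $s_m(\theta)=|x_{2^m}(\theta)|$, with $s_{-1}=s_{-2}=\infty$. By
Lemma~\ref{lem:order}, $s_0>s_1>\dots>s_{N-2}>0$. Let
\[
W_m(\theta)=(-s_{m-1}(\theta),\,s_{m-2}(\theta)).
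\]
Define $\psi_{0,\theta}(y)=s_0(\theta)-y$ and, with $p=2^m$,
\begin{equation}\label{eq:rec}
\psi_{m+1,\theta}(y)=\psi_{m,\sigma^{-p}\theta}
\Bigl(\sqrt{\psi_{m,\theta}(-y)}\Bigr).
\end{equation}

\begin{lem}\label{lem:branches}
For $m\leq N-4$ and $p=2^m$, the function $\psi_{m,\theta}$ is a decreasing
root map on $W_m(\theta)$, and
\begin{itemize}
\item[(a)] $\psi_{m,\theta}\bigl(e_mx_{(i+1)p}(\theta)\bigr)
=x_{ip}(\sigma^{-p}\theta)^2$ for all $i\geq0$ with $(i+1)p\leq2^{N-2}$;
\item[(b)] $\psi_{m,\theta}<s_{m-1}(\sigma^{-p}\theta)^2$ on $W_m(\theta)$.
\end{itemize}
In particular, $\psi_{m,\theta}(s_m(\theta))=0$.
\end{lem}

\begin{proof}
The points in (a) lie in $W_m(\theta)$ by (F1) and Lemma~\ref{lem:order}. The
case $m=0$ is immediate. Suppose the statement holds for $m$, and let
$y\in W_{m+1}(\theta)$. Then $-s_{m-1}(\theta)<-y<s_m(\theta)$. So the square
root in (\ref{eq:rec}) is applied to a positive number, and by (b) its value
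lies in $(0,s_{m-1}(\sigma^{-p}\theta))\subseteq W_m(\sigma^{-p}\theta)$. Hence
$\psi_{m+1,\theta}$ is a decreasing root map. Further,
\[
\psi_{m+1,\theta}(y)<\psi_{m,\sigma^{-p}\theta}(0)
<\psi_{m,\sigma^{-p}\theta}\bigl(-s_{m+1}(\sigma^{-p}\theta)\bigr)
=s_m(\sigma^{-2p}\theta)^2,
\]
which is (b) for $m+1$. Property (a) for $m+1$ follows by applying (a) twice,
because $|x_{(2i+1)p}|=e_mx_{(2i+1)p}$.
\end{proof}

Unfolding (\ref{eq:rec}) shows what these maps are. The map
$y\mapsto\psi_{m,\theta}(e_my)$ consists of $p-1$ successive inverse branches
$\pm\sqrt{y-c}$ of the fibre maps, taken along the critical orbit, followed by
a translation. In particular:
\begin{equation}\label{eq:partial}
\parbox{0.82\textwidth}{for $1\leq k\leq p$, the inverse branch which takes
$I^m_p(\theta)$ to $I^m_k(\sigma^{k-p}\theta)$ is a root map on
$e_mW_m(\theta)$, and it takes pieces to pieces.}
\end{equation}

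\subsection{The main estimate}

Let
\[
Y_m=\max_{\theta}\ \log\frac1{1-s_m(\theta)/s_{m-2}(\theta)},
\]
so that $Y_0=Y_1=0$. A large value of $Y_m$ means that there is almost no space
to the right of $s_m$ in $W_m$.

\begin{lem}\label{lem:sqrt}
$Y_m\leq12\sqrt m$ for all $m\leq N-3$.
\end{lem}

\begin{proof}
Fix $1\leq m\leq N-4$ and $\theta$, and let $p=2^m$. Quantities without an
argument are evaluated at $\theta$. Let $u=|x_{3p}|$, so that $0<u<s_m$, and
put $O=[u,s_m]$. For $0\leq j\leq m$ define
\[
h_j(y)=\psi_{j,\theta}\bigl((-1)^{m-j}y\bigr)\quad(y\in W_m),\qquad
\Lambda_j=\Lambda\bigl(h_j(O),h_j(W_m)\bigr).
\]
We estimate $\Lambda_0$ from above, $\Lambda_m$ from below, and then their
difference.

For $j\leq m-2$ put $L_j=\log\frac{s_j-u}{s_j-s_m}$, with $L_{-1}=L_{-2}=0$.
Let $L=L_{m-2}$. Then $0\leq L\leq Y_m$. Since $h_0$ is affine,
\begin{equation}\label{eq:L0}
\Lambda_0=\log\frac{s_m+s_{m-1}}{u+s_{m-1}}+L\ \leq\ \log2+L .
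\end{equation}

By Lemma~\ref{lem:branches}, $h_m(O)=[0,s_{m+1}(\sigma^{-p}\theta)^2]$, and
$h_m(W_m)$ lies below $s_{m-1}(\sigma^{-p}\theta)^2$. With
$\rho=(s_{m+1}/s_{m-1})(\sigma^{-p}\theta)$, this gives
\begin{equation}\label{eq:Lm}
\Lambda_m\ \geq\ \log\frac1{1-\rho^2}\ \geq\ \log\frac1{1-\rho}-\log2 .
\end{equation}

By (\ref{eq:rec}), $h_{j+1}$ is obtained from $h_j$ by taking a square root and
then applying a root map. So (\ref{eq:loss}) yields
\[
\Lambda_{j+1}\ \leq\ \Lambda_j-2\log\cosh(\ell_j/2),\qquad
\ell_j=\frac12\Bigl|\log\frac{h_j(u)}{h_j(s_m)}\Bigr| .
\]
Consider the $M=\lfloor m/2\rfloor$ indices $j=m-2,m-4,\ldots\geq0$. For these,
$h_j$ is the restriction of $\psi_{j,\theta}$. The latter vanishes at $s_j$ and
is a root map on an interval with right endpoint $s_{j-2}$. Hence (R2) gives
$2\ell_j\geq L_j-L_{j-2}$. Summing over these indices, we get
$\sum\ell_j\geq L/2$. For $m\geq2$, the convexity of $\log\cosh$ now implies
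\[
\Lambda_m\ \leq\ \Lambda_0-2M\log\cosh\frac{L}{4M}.
\]
Together with (\ref{eq:L0}) and (\ref{eq:Lm}), we obtain
\begin{equation}\label{eq:step}
\log\frac1{1-\rho}\ \leq\ \log4+L-2M\log\cosh\frac{L}{4M}.
\end{equation}

For $m=1$ we have $L=0$ and $\Lambda_1\leq\Lambda_0$, so $Y_2\leq\log4$. Now
let $m\geq2$ and assume $Y_m\leq12\sqrt m$. The right side of (\ref{eq:step})
is increasing in $L$, so we may replace $L$ by $12\sqrt m$. Since
$\log\cosh t\geq\frac14\min\{t^2,t\}$ for $t\geq0$,
\[
2M\log\cosh\frac{3\sqrt m}{M}\ \geq\ \min\bigl\{9,\tfrac32\sqrt m\bigr\}
\ >\ \log4 .
\]
As $\theta$ was arbitrary, $Y_{m+1}\leq12\sqrt m$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:real}}

Let $m\leq N-4$ and $p=2^m$. The interval
$J_m=[-s_{m+1},s_m]=e_mI^m_p(\theta)$ satisfies
\[
\Lambda(J_m,W_m)\ \leq\ \log4+Y_m+Y_{m+1}.
\]
By Lemma~\ref{lem:sqrt} and (R1), there is $D\leq e^{C\sqrt N}$ which bounds
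both $e^{\Lambda(J_m,W_m)}$ and the distortion on $J_m$ of every root map on
$W_m$, for all such $m$ and all $\theta$. The map $\psi_{m,\theta}$ sends $J_m$
onto $[0,s_m(\sigma^{-p}\theta)^2]$. Arguing as for (\ref{eq:Lm}), we find on
every fibre
\begin{equation}\label{eq:upper}
s_m/s_{m-1}\ \leq\ 1-\frac1{2D}\qquad(1\leq m\leq N-4).
\end{equation}

Now fix $m\leq N-6$. Write $u=|x_{3p}|$, $r=s_{m+1}/s_m$ and $v=u/s_m$, and let
$\theta'=\sigma^p\theta$ and $\theta''=\sigma^{2p}\theta$. The map
$\psi_{m,\theta'}$ sends $[u,s_m]$ onto $[0,s_{m+1}(\theta)^2]$ and $J_m$ onto
$[0,s_m(\theta)^2]$. Therefore
\begin{equation}\label{eq:v}
D^{-1}r(\theta)^2\ \leq\ 1-v(\theta')\ \leq\ 2Dr(\theta)^2 .
\end{equation}
Likewise, $\psi_{m,\theta''}$ sends $[-s_{m+1},s_{m+2}]$ onto
$[u(\theta')^2,s_m(\theta')^2]$, so that
\[
\tfrac12r(\theta'')\ \leq\ D\bigl(1-v(\theta')^2\bigr)\ \leq\ 4D^2r(\theta)^2 .
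\]
The function $r$ is continuous and positive on a compact space. Choosing
$\theta$ where it is minimal, we obtain
\begin{equation}\label{eq:lower}
\min r\ \geq\ \frac1{8D^2}.
\end{equation}

The pieces of $J_m$ are $[-s_{m+1},s_{m+2}]$, $(s_{m+2},u)$ and $[u,s_m]$. We
have $|J_m|\leq2s_m$, and $u>s_{m+1}$ by (F1) and Lemma~\ref{lem:order}. By
(\ref{eq:upper}) and (\ref{eq:v}), the relative lengths of the three pieces are
therefore at least
\[
\frac{\min r}{2},\qquad\frac{\min r}{4D}\qquad\text{and}\qquad
\frac{(\min r)^2}{2D}.
\]
In view of (\ref{eq:lower}), this proves the proposition for $k=p$. By
(\ref{eq:partial}), the other values of $k$ cost one more factor $D$. \qed

\section{Estimates for the unforced map}\label{sec:area}

We apply (\ref{eq:partial}) to $F$, for which \cond{N} holds for all $N$. Let
$p=2^m$ and $1\leq k\leq p$. All critical values of the iterates of $F$ are
real. So the inverse branch of $F^{p-k}$ from $I^m_p$ to $I^m_k$ extends
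univalently to $(\C\setminus\R)\cup e_mW_m$. By (F2), this domain contains a
neighbourhood of $I^m_p$ of radius comparable to $|I^m_p|$. Koebe's distortion
theorem gives
\begin{equation}\label{eq:koebe}
C^{-1}\frac{|I^m_p|}{|I^m_k|}\ \leq\ |DF^{p-k}|\ \leq\ C\frac{|I^m_p|}{|I^m_k|}
\qquad\text{on }I^m_k ,
\end{equation}
and shows that $F^{p-k}$ maps the complex $C^{-1}|I^m_k|$-neighbourhood of
$I^m_k$ into the disc of radius $C|\xi_p|$ around $0$. Moreover, (F2) implies
\begin{equation}\label{eq:sizes}
|I^m_k|\geq\kappa^m,\qquad\tfrac12\kappa^m\leq|\xi_p|\leq2(1-\kappa)^m .
\end{equation}

\subsection{The area of the non-escaping set}

\begin{prop}\label{prop:area}
The set $\Omega_j=\{z\in\C\mid|F^j(z)|\leq5\}$ has area at most $Cj^{-\gamma}$.
\end{prop}

\begin{proof}
Let $P\subseteq[-2,2]$ be the closure of the critical orbit, and let $\eta>0$
be small. The set $P$ is covered by the intervals of each level. By the remarks
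above, an orbit which comes within distance $\eta$ of $P$ later enters
$\D_{C\eta^\gamma}$. According to (F3), the points with such an orbit form a
set of area at most $C\eta^\gamma$.

To treat the remaining points, let
$E=\{w\mid|w|\leq5,\ \dist(w,P)\geq\eta\}$ and
\[
\mathcal L_k(w)=\sum_{F^k(z)=w}|DF^k(z)|^{-2}.
\]
The integral of $\mathcal L_k$ over a set is the area of its $k$-th preimage.
Let $B$ be the disc of radius $\frac12$ around $6i$. Its preimages $F^{-k}(B)$,
$k\geq0$, are pairwise disjoint and contained in $\D_7$. Thus
$\sum_k\int_B\mathcal L_k\leq49\pi$.

A point $w\in E$ in the closed upper half-plane can be joined to $B$ by a chain
of $O(\log(1/\eta))$ discs whose doubles avoid $P$: first move vertically away
from the real axis. All inverse branches of $F^k$ are univalent on the doubled
discs. Koebe's theorem therefore gives
$\mathcal L_k(w)\leq\eta^{-C}\mathcal L_k(w')$ for all $w'\in B$. The lower
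half-plane is symmetric, and so
\[
\sum_{k\geq0}\area F^{-k}(E)\ \leq\ C\eta^{-C}.
\]

The region $\{|z|>5\}$ is forward invariant. Hence a point of $\Omega_j$ whose
orbit keeps distance $\eta$ from $P$ belongs to $F^{-k}(E)$ for all $k\leq j$.
These points have total area at most $C\eta^{-C}/j$. It remains to choose
$\eta$ as a small negative power of $j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(b)}

Let $N=n+3$ and $\Delta=\sup|c-c_\infty|$. By Lemma~\ref{lem:bands}, it
suffices to verify \cond{N}. From (F1), (\ref{eq:koebe}) and (\ref{eq:sizes})
at level $N$, there is an absolute constant $A>1$ with
\[
|\xi_k|\geq A^{-N},\qquad|DF^{k-i}(\xi_i)|\leq A^N\qquad(1\leq i\leq k<2^N).
\]
Fix $\theta$ and let $y_k=x_k(\sigma^k\theta)-\xi_k$. Then $y_0=0$ and
\[
y_{k+1}=(2\xi_k+y_k)y_k+c(\sigma^k\theta)-c_\infty .
\]
If $|y_i|\leq2^{-N}|\xi_i|$ for all $i<k$, where $k<2^N$, then
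\[
|y_k|\ \leq\ \Delta\sum_{i=1}^k(1+2^{-N})^{k-i}|DF^{k-i}(\xi_i)|
\ \leq\ 3(2A)^N\Delta .
\]
This is at most $2^{-N}|\xi_k|$ if $\Delta\leq\lambda_1^n$ and $\lambda_1$ is
small enough. By induction, $x_k$ has the sign of $\xi_k$ for all
$1\leq k<2^N$. \qed

\section{The pull-back: Proof of Theorem \ref{thm:signs}}\label{sec:proof}

Assume \cond{N} with $N\geq8$, and let $n=N-5$. We call a homeomorphism of $\C$
\emph{real} if it commutes with complex conjugation and is increasing on $\R$.

\subsection{The initial map}

\begin{lem}\label{lem:qc}
For every $\theta$ there is a real $K$-quasiconformal map $\Phi^0_\theta$, with
$K\leq e^{C\sqrt N}$, which is the identity outside the square $[-3,3]^2$ and
satisfies $\Phi^0_\theta(\xi_k)=x_k(\theta)$ for $1\leq k\leq2^{n+1}$.
\end{lem}

\begin{proof}
Choose $\delta=e^{-C\sqrt N}\leq\min\{\kappa,\frac14\}$ below the bound of
Proposition~\ref{prop:real}. For an interval $I$, let $Q(I)$ be the square with
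horizontal and vertical sides of length $(1+\delta)|I|$, centred at the
midpoint of $I$. Let $H^m_k$ be the real similarity which takes $I^m_k$ to
$I^m_k(\theta)$. It maps $Q(I^m_k)$ onto $Q(I^m_k(\theta))$, and by
Lemma~\ref{lem:order} it matches the endpoints correctly.

Let $m<n$. In both configurations, a square of level $m$ contains two squares
of level $m+1$. Rescale the large square to $[0,1]\times[-\frac12,\frac12]$.
The small squares then have side lengths, mutual distance and distances to the
boundary at least $\eta=\delta^2/4$. We construct a homeomorphism of the large
square which is the identity on its boundary and maps the two small squares of
the first configuration onto those of the second by similarities.

Let $\chi$ be the piecewise affine homeomorphism of $[0,1]$ which matches the
abscissae of the four vertical sides. Let $w(y)$ equal $1$ for
$|y|\leq\frac12-\eta$ and decrease linearly to $0$ at $|y|=\frac12$. First apply
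\[
(x,y)\ \mapsto\ \bigl(x+w(y)(\chi(x)-x),\ y\bigr).
\]
Then apply $(x,y)\mapsto(x,\tau_x(y))$, where $\tau_x$ is defined as follows.
For $x$ below one of the two target squares, $\tau_x$ is the odd piecewise
affine homeomorphism of $[-\frac12,\frac12]$ which takes the old half-height of
that square to the new one. For $x=0$ and $x=1$ it is the identity. For all
other $x$, we interpolate linearly in $x$. Both maps have triangular
derivatives with diagonal entries in $[\eta,\eta^{-1}]$ and off-diagonal entry
at most $\eta^{-1}$ in modulus. Their composition has the required properties,
and its dilatation is at most $\eta^{-C}$.

Undoing the rescaling, we use this map on the part of $Q(I^m_k)$ outside its
two small squares. On the squares of level $n$ we use $H^n_k$. Both $I^0_1$ and
$I^0_1(\theta)$ lie in $(-2,2)$ and have length greater than one, so the same
construction with a single small square works on $[-3,3]^2\setminus Q(I^0_1)$.
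All these maps agree with $H^m_k$ on $\partial Q(I^m_k)$, and hence they fit
together. As they act on regions with disjoint interiors, the dilatation of the
resulting map is still at most $\eta^{-C}$. The points
$\xi_1,\dots,\xi_{2^{n+1}}$ are the endpoints of the intervals of level $n$, so
they have the required images.
\end{proof}

\subsection{Lifting along the base orbit}

We construct real $K$-quasiconformal maps $\Phi^j_\theta$, for $j\leq2^n$, such
that
\begin{equation}\label{eq:marks}
\Phi^j_\theta(\xi_k)=x_k(\theta)\qquad(1\leq k\leq2^{n+1}-j)
\end{equation}
and, for $j\geq1$,
\begin{equation}\label{eq:lift}
\Phi^j_\theta(z)^2+c(\theta)=\Phi^{j-1}_{\sigma\theta}(z^2+c_\infty).
\end{equation}
Suppose the maps $\Phi^{j-1}_\theta$ are given. By (\ref{eq:marks}) with $k=1$,
the map $\Phi^{j-1}_{\sigma\theta}$ sends the critical value $c_\infty$ of $F$
to the critical value $c(\theta)$ of $f_\theta$. It therefore lifts to an odd
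homeomorphism $\Phi^j_\theta$ satisfying (\ref{eq:lift}). The lift is unique up
to sign, and we take the one which is increasing on $\R$. It is again real and
$K$-quasiconformal. For $k\leq2^{n+1}-j$, equation (\ref{eq:lift}) gives
$\Phi^j_\theta(\xi_k)=\pm x_k(\theta)$. The sign is $+$, because $\xi_k$ and
$x_k(\theta)$ have the same sign. This proves (\ref{eq:marks}).

Now let $j=2^n$ and $\Phi=\Phi^j_\theta$. Iterating (\ref{eq:lift}) gives
\[
f^j_\theta\circ\Phi=\Phi^0_{\sigma^j\theta}\circ F^j .
\]
The map $\Phi^0_{\sigma^j\theta}$ is the identity outside $\D_5$, so $\Phi$ is
conformal outside $\Omega_j$. As $|c|<2$, we also have
$\Phi(\Omega_j)=\{|f^j_\theta|\leq5\}\subseteq\overline{\D_5}$.

All the lifts are odd and tangent to the identity at infinity. Hence
\[
\Phi(z)=z+\frac bz+O(z^{-3}),\qquad\Phi^{j-1}_{\sigma\theta}(z)=z+O(z^{-1})
\]
for some $b\in\C$. Comparing the constant terms in (\ref{eq:lift}) shows that
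\[
c(\theta)-c_\infty=-2b .
\]
On the other hand, the Cauchy--Pompeiu formula gives
$b=\frac1\pi\int_{\Omega_j}\bar\partial\Phi$. Since
$|\bar\partial\Phi|^2\leq K\det D\Phi$ almost everywhere, the Cauchy--Schwarz
inequality yields
\[
|b|\ \leq\ \frac1\pi\bigl(\area\Omega_j\bigr)^{1/2}
\bigl(K\area\Phi(\Omega_j)\bigr)^{1/2}
\ \leq\ C\bigl(K\area\Omega_j\bigr)^{1/2}.
\]
Finally, Lemma~\ref{lem:qc} and Proposition~\ref{prop:area} with $j=2^{N-5}$
give
\[
|c(\theta)-c_\infty|\ \leq\ Ce^{C\sqrt N}2^{-\gamma N}\ \leq\ C\lambda_2^N
\]
for an absolute constant $\lambda_2<1$. This proves Theorem~\ref{thm:signs}
and completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
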